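\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem*{TA}{\sc theorem A}
\newtheorem*{TB}{\sc theorem B}
\newtheorem*{TC}{\sc theorem C}

\newtheorem{thm}{\sc theorem}[section]
\newtheorem{pro}[thm]{\sc proposition}
\newtheorem{lem}[thm]{\sc lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{\sc definition}
\newtheorem{ntt}[thm]{\sc notation}
\newtheorem{qst}[thm]{\sc question}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{\sc remark}

\def\S{{\bf S}}
\def\D{{\bf D}}
\def\H{{\bf H}}
\def\BB{{\mathcal B}}
\def\LL{{\mathcal L}}
\def\UU{{\mathcal U}}
\def\id{{\rm id}}
\def\Int{{\rm Int}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Convex Hypersurfaces and Characteristic Flows]
{Convex Hypersurfaces, Characteristic Flows and H\"older Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This paper determines how smoothly a closed hypersurface, in a contact manifold of dimension at least five, can be approximated by convex ones. Approximation is always possible in the H\"older topology $C^{0,\theta}$, for every $\theta<1$. It fails in the $C^1$ topology, in every isotopy class. The first result sharpens the $C^0$ theorem of Honda-Huang, and the second the $C^2$ counterexamples of Chaidez. Both come from reading convexity as a scalar inequality along the characteristic flow of an even contact structure, as Bertelson-Meigniez do for the Liouville condition. We combine this with a squeezing of the Honda-Huang plugs for the first result, and with Plykin's attractor for the second.
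\end{abstract}
\maketitle

\section{introduction}

A hypersurface in a contact manifold is \emph{convex} if some contact vector field is transverse to it. In dimension three, Giroux \cite{giroux} proved that convex surfaces are $C^\infty$-dense. In higher dimensions, Honda-Huang \cite{hh} proved that convex hypersurfaces are $C^0$-dense (see also Eliashberg-Pancholi \cite{ep}), and Chaidez \cite{chaidez} that they are not $C^2$-dense. Between these two results lie all the H\"older topologies, and the $C^1$ topology, which is the natural one for a transversality condition. To our knowledge, these cases were open. We settle them all: \emph{in every contact manifold of dimension at least five, in every isotopy class of closed hypersurfaces, and for every real $r\ge0$, the convex hypersurfaces are $C^r$-dense if and only if $r<1$.}

\subsection{Existence of robustly nonconvex hypersurfaces}

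Theorem $A$ in Section \ref{nonconvex_sec} modifies any closed hypersurface, inside an arbitrarily small ball, so that no $C^1$-close hypersurface is convex. The same statement with $C^2$ instead of $C^1$ is due to Chaidez-Huang \cite{ch}.

\medskip
The examples of \cite{chaidez} and \cite{ch} rely on blenders and robust heterodimensional dynamics, which require a $C^1$ control on the characteristic flow. A $C^1$ perturbation of the hypersurface only gives a $C^0$ control on this flow, so the obstruction has to be topological. Ours is a connecting orbit which is forced by Brouwer's fixed point theorem.

\subsection{Making hypersurfaces convex}

Theorem $B$ in Section \ref{convex_sec} makes any closed hypersurface convex by a perturbation which is small in $C^{0,\theta}$, for any given $\theta<1$. We use the plugs of Honda-Huang as they are. The new tool, in Section \ref{squeeze_sec}, realizes \emph{any} modification of a thin flow box at a H\"older cost which depends on the box, but not on the modification. The same tool shows that the examples of Theorem $A$ are H\"older-dense too (Theorem $C$).

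\subsection{Convexity along the characteristic flow}

The starting point is the method by which Bertelson-Meigniez \cite{bm} construct conformal symplectic structures. They first build an even contact structure, from contact structures on the leaves of an auxiliary foliation transverse to the characteristic direction. The Liouville condition then becomes a scalar inequality along the characteristic flow. It is solved by a Lyapunov function where the flow is transient, and by holonomy where it is recurrent.

\medskip
Giroux's criterion for convexity is the same inequality, for a conformal factor which is allowed to change sign. In Section \ref{elements_sec}, we express its solvability in terms of the expansion of the form along the orbits. Both theorems are then proved by prescribing the holonomy of the characteristic foliation between contact slices.

\begin{ntt}
Throughout, $(M,\xi=\ker\alpha)$ is a cooriented contact manifold of dimension $2n+1\ge5$. A \emph{hypersurface} is a smooth embedding $j:\Sigma\to M$ of an oriented $2n$-manifold; it is often identified with its image. The $C^{0,\theta}$ distance between two such maps is measured through any fixed embedding of $M$ in a Euclidean space. The contact isotopy extension theorem, the contact disc theorem and the neighborhood theorems are used as in \cite{geiges}.
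\end{ntt}

\section{Elements of convex hypersurface theory}\label{elements_sec}

Given a hypersurface, put $\beta=j^*\alpha$, and choose a volume form $\Omega$ on $\Sigma$. Define a vector field $Z$ and a function $\chi$ by
\begin{equation}\label{Z_eqn}
\iota_Z\Omega=n\,\beta\wedge(d\beta)^{n-1},\qquad (d\beta)^n=\chi\,\Omega .
\end{equation}
One has $\beta(Z)=0$ and $\iota_Zd\beta=\chi\beta$. (The second identity is clear where $d\beta$ is nondegenerate, and it is polynomial in $\beta$ and $d\beta$.) Hence
\begin{equation}\label{lie_eqn}
\LL_Z\beta=\chi\beta .
\end{equation}
The zeros of $Z$ are those of $\beta$, namely the points where $T\Sigma=\xi$. There, $d\beta$ is nondegenerate, and the zero is called \emph{positive} or \emph{negative} according to the sign of $\chi$. Elsewhere, $\ker\beta$ is an even contact structure, and $Z$ spans its characteristic foliation.

\begin{rmk}\label{C1_rmk}
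The forms $j^*\alpha$ and $j^*d\alpha$ only involve the $1$-jet of $j$. So, by (\ref{Z_eqn}), a $C^1$-small perturbation of $j$ changes both $Z$ and $\chi$ by a uniformly small amount.
\end{rmk}

\begin{lem}[Giroux \cite{giroux}]\label{giroux_lem}
A closed hypersurface is convex if and only if it carries a smooth function $u$ such that
\begin{equation}\label{convex_eqn}
\chi u-Z\cdot u>0 .
\end{equation}
\end{lem}

\begin{proof}
The contact vector fields are the fields $X_u$ defined by $\alpha(X_u)=u$ and $\iota_{X_u}d\alpha=(R\cdot u)\alpha-du$, where $u$ is any function and $R$ is the Reeb field. In restriction to $\Sigma$,
$$\iota_{X_u}\big(\alpha\wedge(d\alpha)^n\big)=u(d\beta)^n-n\,du\wedge\beta\wedge(d\beta)^{n-1}=(\chi u-Z\cdot u)\,\Omega .$$
So, $X_u$ is transverse to $\Sigma$ if and only if $\chi u-Z\cdot u$ does not vanish. One can change the sign of $u$ near each component of $\Sigma$.
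\end{proof}

\begin{rmk}
Where $u>0$, Inequality (\ref{convex_eqn}) reads $\chi+Z\cdot\log(1/u)>0$. This is the criterion of \cite{bm}, Section 2, for $\beta/u$ to be a Liouville form, in the case of a vanishing Lee form.
\end{rmk}

\begin{dfn}\label{obstructing_dfn}
An orbit $\gamma:\R\to\Sigma$ of $Z$ is \emph{obstructing} if the function
$$t\mapsto\int_0^t\chi(\gamma(\tau))\,d\tau$$
is bounded from below on the whole of $\R$.
\end{dfn}

Changing $\Omega$, or its sign, only reparametrizes this function. Multiplying $\beta$ by $e^f$ reparametrizes it and adds the bounded term $f(\gamma(t))-f(\gamma(0))$. Let us call \emph{equivalence} any diffeomorphism between two manifolds endowed with $1$-forms which carries the first form to a positive multiple of the second. Then, equivalences between closed hypersurfaces preserve the obstructing orbits.

\begin{lem}\label{criterion_lem}
A closed hypersurface is convex if and only if it has no obstructing orbit.
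\end{lem}

It is known that orbits going from a negative to a positive invariant set prevent convexity (\cite{giroux}, \cite{hh}, \cite{breen}, \cite{ch}). The proof below is the classical argument for linear cocycles without bounded orbits, see Ma\~n\'e \cite{mane}.

\begin{proof}
Let $(\varphi^t)$ be the flow of $Z$, and put
$$e_x(t)=\exp\Big(-\int_0^t\chi(\varphi^\tau(x))\,d\tau\Big).$$
The orbit of $x$ is obstructing if and only if $e_x$ is bounded. For any function $u$,
\begin{equation}\label{derivative_eqn}
\frac d{dt}\big(e_x(t)\,u(\varphi^t(x))\big)=-e_x(t)\,(\chi u-Z\cdot u)(\varphi^t(x)).
\end{equation}

Assume that $u$ satisfies (\ref{convex_eqn}) and that $e_x$ is bounded. Then $e_x(t)u(\varphi^t(x))$ is bounded and strictly decreasing, and (\ref{derivative_eqn}) shows that $e_x$ is integrable. So is its derivative, since $|e_x'|\le e_x\max|\chi|$. Hence $e_x$, and also $e_x(t)u(\varphi^t(x))$, tend to $0$ at both ends of $\R$: a contradiction.

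Conversely, assume that no $e_x$ is bounded. By compactness, there is $T_0$ such that every $e_x$ exceeds $2$ somewhere on $[-T_0,T_0]$. Let $T=(k+1)T_0$, and fix $x$. Starting from $t_0=0$, and as long as $|t_i|\le T-T_0$, choose $t_{i+1}$ such that $|t_{i+1}-t_i|\le T_0$ and $e_x(t_{i+1})>2e_x(t_i)$. Since $e_x$ is bounded on $[-T,T]$, the process stops. It does so after more than $k$ steps, at a distance less than $T_0$ from $T$ or from $-T$. Thus, for $k$ large enough and for every $x$,
$$e_x(T)+e_x(-T)\ge 2^k\exp(-T_0\max|\chi|)>2 .$$
Define $u(x)=\int_{-T}^0e_x-\int_0^Te_x$. Then
$$e_x(t)\,u(\varphi^t(x))=\int_{t-T}^te_x-\int_t^{t+T}e_x ,$$
and (\ref{derivative_eqn}) at $t=0$ gives $(\chi u-Z\cdot u)(x)=e_x(T)+e_x(-T)-2>0$.
\end{proof}

Given a manifold $Y$ with a contact form $\alpha_Y$, we endow $Y\times T^*\R$ and $Y\times T^*\S^1$ with the contact form $\alpha_Y+s\,dt$, where $t$ is the base coordinate and $s$ the fibre coordinate. Multiplying $\alpha_Y$ and $s$ by a same positive function on $Y$ does not change the contact structure.

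\begin{lem}\label{graph_lem}
Let $(\psi_t)$ be a contact isotopy of $Y$, with Hamiltonian $G_t$. Then, $(y,t)\mapsto(\psi_t(y),t,-G_t(\psi_t(y)))$ is an equivalence from $(Y\times\R,\alpha_Y)$ onto the graph $\{s=-G_t(y)\}$.

On this graph, the characteristic curves are the images of the lines $\{y\}\times\R$. The integral of $\chi$ along such a curve, from $t=0$ to $t=1$, is the value at $y$ of the logarithm of $\psi_1^*\alpha_Y/\psi_0^*\alpha_Y$.
\end{lem}

\begin{proof}
The graph carries the form $\alpha_Y-G_t\,dt$, whose pullback is $\psi_t^*\alpha_Y$. The last assertion follows from (\ref{lie_eqn}).
\end{proof}

Our local model is the Heisenberg group $\H=\R^{2n-2}\times\R$, with coordinates $(w,z)$, $w=(x_1,y_1,\dots,x_{n-1},y_{n-1})$, and with the left invariant form
$$\alpha_\H=dz+\tfrac12\sum(x_i\,dy_i-y_i\,dx_i).$$
The left translations are affine maps. The dilation $\delta_\lambda(w,z)=(\lambda w,\lambda^2z)$ multiplies $\alpha_\H$ by $\lambda^2$. One denotes by $B_r=\{|w|^4+16z^2\le r^4\}$ the ball of the left invariant Kor\'anyi distance. Put
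$$W=\H\times T^*\R,\qquad W_0=\{s=0\}\subset W .$$
A \emph{flow box} in $\Sigma$ is a compact domain equivalent to $(N\times I,\alpha_\H)$, where $N\subset\H$ is a compact ball and $I$ is a compact interval. By Darboux's theorem on a transversal and by (\ref{lie_eqn}), every point where $\beta\neq0$ is interior to a flow box. The germ of $\xi$ along $\Sigma$ is determined by $\beta$, up to a contactomorphism. So, we can identify a neighborhood of a flow box in $(M,\Sigma)$ with a neighborhood of $N\times I$ in $(W,W_0)$.

\section{Existence of robustly nonconvex hypersurfaces}\label{nonconvex_sec}

Call a closed hypersurface $j$ \emph{$C^1$-robustly nonconvex} if no smooth embedding sufficiently $C^1$-close to $j$ is convex.

\begin{TA}
In a contact manifold of dimension $2n+1\ge5$, let $\Sigma$ be a closed hypersurface, and let $O$ be an open set which meets $\Sigma$.

Then, some isotopy compactly supported in $O$ carries $\Sigma$ to a $C^1$-robustly nonconvex hypersurface.
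\end{TA}

The stable manifold of a positive zero or of a positive hyperbolic closed orbit has dimension at most $n$. So has the unstable manifold of a negative one. In $\Sigma$, which has dimension $2n$, they generically miss each other. We shall build a positive invariant set whose stable set is a topological manifold of dimension $n+1$, and which cannot be missed.

Gaining a dimension in this way, by means of an attractor, is an old device in smooth dynamics: see Abraham-Smale \cite{as}, Simon \cite{simon}, and Asaoka \cite{asaoka}, who uses Plykin's attractor. Liouville forms have been derived from hyperbolic systems by Mitsumatsu \cite{mitsumatsu} and Huang \cite{huang}.

\medskip
We begin with a variant of the covering relations of \cite{zg}. Denote by $\D$ the compact unit ball of $\R^{n-1}$.

\begin{dfn}\label{block_dfn}
Let $c:S\times V\to Y$ be a topological embedding into a manifold, where $S$ is a nonempty compact space and $V\subset\R^{n-1}$ is an open set containing $\D$. The set $\BB=c(S\times\D)$, endowed with the chart $c$, is called a \emph{block}.

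A continuous map $\phi:\BB\to Y$ \emph{stretches $\BB$ across} a block $\BB'$, with chart $c'$, if
\begin{itemize}
\item $\phi(\BB)$ lies in the interior of the image of $c'$, so that one can write $(c')^{-1}\circ\phi\circ c=(\phi^s,\phi^u)$;
\item There is a continuous map $A:S\to{\rm GL}(n-1,\R)$ such that, for every $(b,v)\in S\times\D$,
\begin{equation}\label{stretch_eqn}
\|A(b)^{-1}\|\,\big(1+|\phi^u(b,v)-A(b)v|\big)<1 .
\end{equation}
\end{itemize}
\end{dfn}

This property is stable under uniformly small perturbations of $\phi$.

\begin{lem}\label{brouwer_lem}
Let $(\BB_i)_{i\in\mathbb Z}$ be blocks, and let $\phi$ be a continuous map which stretches each $\BB_i$ across $\BB_{i+1}$. Then, there are points $y_i\in\BB_i$ such that $\phi(y_i)=y_{i+1}$ for every $i\in\mathbb Z$.
\end{lem}

\begin{proof}
By compactness and a diagonal extraction, it is enough to find $y_i$ for $|i|\le k$. Write $\phi^s_i$, $\phi^u_i$, $A_i$ for the data of the $i$-th transition. Fix $b_{-k}\in S_{-k}$, and put $v_k=0$. Given $v=(v_{-k},\dots,v_{k-1})\in\D^{2k}$, define inductively $b_{i+1}=\phi^s_i(b_i,v_i)$, and put
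$$T(v)_i=A_i(b_i)^{-1}\Big(v_{i+1}-\big(\phi_i^u(b_i,v_i)-A_i(b_i)v_i\big)\Big).$$
By (\ref{stretch_eqn}), $T$ is a continuous self-map of $\D^{2k}$. Brouwer's theorem gives a fixed point. For this point, $v_{i+1}=\phi^u_i(b_i,v_i)$ for every $i$, so the points with coordinates $(b_i,v_i)$ work.
\end{proof}

\begin{pro}\label{blocks_pro}
For every $n\ge2$, there exist on $\H$ a compactly supported contact isotopy from the identity to a map $\phi$, a contact form $\alpha_1$ which is a positive multiple of $\alpha_\H$, and three blocks $\BB_-$, $\BB_0$, $\BB_+$, such that
\begin{enumerate}
\item $\phi$ stretches $\BB_-$ across $\BB_-$ and across $\BB_0$, and stretches $\BB_0$ and $\BB_+$ across $\BB_+$;
\item The function $\phi^*\alpha_1/\alpha_1$ is less than $1$ on $\BB_-$, and more than $1$ on $\BB_+$.
\end{enumerate}
\end{pro}

\begin{proof}
We work in the cosphere bundle $\pi:Y=S^*\R^n\to\R^n$, whose points are written $(x,[\zeta])$, with the contact form $\alpha_Y=(\zeta/|\zeta|)\circ d\pi$. This is enough. Indeed, $Y$ is contactomorphic to $J^1\S^{n-1}$. Every compact subset of the latter can be contracted into any neighborhood of the zero section, hence has a neighborhood which embeds in $\H$, close to a Legendrian sphere.

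\medbreak
\emph{The positive block ---}
Plykin (\cite{plykin}, see also \cite{kh}, Section 17.2) has constructed an orientation-preserving diffeomorphism $g_0$ of $\R^2$ having a hyperbolic attractor whose stable and unstable bundles are of rank one. Let $g=g_0\times\frac12\id$ on $\R^n=\R^2\times\R^{n-2}$. Its attractor has a compact neighborhood $N$, contained in the basin, such that $g(N)\subset\Int(N)$. The stable manifolds define on $N$ a continuous, $g$-invariant hyperplane field $E^s$, which contains the factor $\R^{n-2}$. After replacing $g$ by a power, we have at every $x\in N$:
\begin{itemize}
\item The norm of $Dg_x$ restricted to $E^s_x$ is at most $1/2$;
\item The norm $a(x)$ of the induced map $\R^n/E^s_x\to\R^n/E^s_{g(x)}$ is at least $2$.
\end{itemize}
After a modification outside a large ball, $g$ is the end of a compactly supported isotopy of $\R^n$. So, its lift
$$\hat g(x,[\zeta])=(g(x),[\zeta\circ Dg_x^{-1}])$$
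is the end of a compactly supported contact isotopy of $Y$.

Let $S_+$ be the compact set of the pairs $b=(x,\eta)$, where $x\in N$ and $\eta$ is a unit covector whose kernel is $E^s_x$. The space $\eta^\perp$ has the orthonormal basis $(J\eta,dx_3,\dots,dx_n)$, where $J$ is the quarter turn of the first factor. We thus identify $\eta^\perp$ with $\R^{n-1}$. For a small $\epsilon>0$, define the block $\BB_+$ by the chart
$$c_+:S_+\times\R^{n-1}\to Y,\qquad c_+(x,\eta,v)=(x,[\eta+\epsilon v]).$$

One has $\eta\circ Dg_x^{-1}=a(x)^{-1}\eta'$, where $(g(x),\eta')\in S_+$. For $v\in\eta^\perp$, write
$$v\circ Dg_x^{-1}=L_b(v)+\ell_b(v)\,\eta',\qquad L_b(v)\in(\eta')^\perp .$$
Through the restriction of the covectors to $E^s$, the map $L_b^{-1}$ is the transpose of $Dg_x|_{E^s_x}$. So, $\|L_b^{-1}\|\le1/2$. In the chart $c_+$, for $v\in\D$,
$$\hat g(x,\eta,v)=\Big(g(x),\ \eta',\ \frac{a(x)L_b(v)}{1+\epsilon\,a(x)\ell_b(v)}\Big).$$
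Thus, for $\epsilon$ small enough, $\hat g$ stretches $\BB_+$ across itself, with $A(b)=a(x)L_b$ and $\|A(b)^{-1}\|\le1/4$. Moreover,
$$\hat g^*\alpha_Y=\frac{|\zeta|}{|\zeta\circ Dg_x^{-1}|}\,\alpha_Y ,$$
and this factor equals $a(x)\ge2$ for $\zeta=\eta$. We fix $\epsilon$ so small that it exceeds $1$ on $\BB_+$.

\medbreak
\emph{The negative block ---}
Let $\UU$ be the unbounded component of $\R^n\setminus N$. The set $g^{-1}(\Int(N))$ is a neighborhood of $N$, so it contains a point $x_*\in\UU$. Choose a ball in $\UU$, far from $x_*$ and from the support of $g$. Over this ball, choose in $Y$ a Darboux chart
$$\{(q,p,z)\in\R^{n-1}\times\R^{n-1}\times\R\ :\ |q|\le5,\ |p|\le1,\ |z|\le1\}.$$
Rescale $\alpha_Y$, away from $\pi^{-1}(N)$, so that it equals $dz-p\,dq$ in the chart. The map
$$\Lambda(q,p,z)=(4q,\ p/16,\ z/4)$$
multiplies this form by $1/4$. Fix $q_0$ with $|q_0|=2$. For a small $\epsilon'>0$, let $S=\{|p|\le\epsilon',\ |z|\le\epsilon'\}$. On the domain $S\times\{|q|<5\}$, consider the two disjoint blocks
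\begin{itemize}
\item $\BB_-=S\times\{|q|\le1\}$, with the coordinate $v=q$;
\item $\BB_0=S\times\{|q-q_0|\le1/2\}$, with the coordinate $v=2(q-q_0)$.
\end{itemize}
The map $\Lambda$ stretches $\BB_-$ across itself, with $\Lambda^u=4v$. It also stretches $\BB_-$ across $\BB_0$, since then $\Lambda^u=8v-2q_0$, and $(1+4)/8<1$.

\medbreak
\emph{The connection ---}
Choose $b_0\in S_+$ over the point $g(x_*)\in\Int(N)$. The disc $v\mapsto c_+(b_0,4v)$, $v\in\D$, is smooth and Legendrian, since it lies in a fibre of $\pi$. So is the disc $\{p=0,z=0\}$ of $\BB_0$. By the Legendrian neighborhood theorem, for $\epsilon'$ small enough, there is a contact embedding $e:\BB_0\to Y$, preserving the coorientation, which maps the point with coordinate $v$ of the second disc to $c_+(b_0,4v)$. After decreasing $\epsilon'$ again, $e$ stretches $\BB_0$ across $\BB_+$, with $A=4\,\id$; and $\hat g^{-1}(e(\BB_0))$ lies over a small neighborhood of $x_*$ in $\UU$.

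Both $\BB_-$ and $\BB_0$ are star-shaped with respect to some contact dilations, and $\pi^{-1}(\UU)$ is connected. The sets $\Lambda(\BB_-)$ and $\hat g^{-1}(e(\BB_0))$ are disjoint. By the contact disc theorem, a contact isotopy compactly supported in $\pi^{-1}(\UU)$ ends with a map $\phi_1$ such that
$$\phi_1=\Lambda\ \text{ on }\BB_-,\qquad\phi_1=\hat g^{-1}\circ e\ \text{ on }\BB_0 .$$
Then $\phi=\hat g\circ\phi_1$ equals $\Lambda$ on $\BB_-$, equals $e$ on $\BB_0$, and equals $\hat g$ on $\BB_+$. Properties (1) and (2) follow.
\end{proof}

Choose the isotopy of Proposition \ref{blocks_pro} to be stationary near $t=0$ and $t=1$, so that its Hamiltonian $G_t$, with respect to $\alpha_1$, is parametrized by $\S^1=\R/\mathbb Z$. Let $N_1\subset\H$ be a compact ball whose interior contains the blocks and the support of the isotopy. Define
$$P=N_1\times\S^1,\qquad\beta_P=\alpha_1-G_t\,dt .$$
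By a \emph{copy of $P$} in a hypersurface, we mean a domain equivalent to $(P,\beta_P)$.

\begin{lem}\label{robust_lem}
Every closed hypersurface which contains a copy of $P$ is $C^1$-robustly nonconvex.
\end{lem}

\begin{proof}
Convexity does not depend on the choices of $\alpha$ and $\Omega$. So, we can assume that $\beta=\beta_P$ and $Z\cdot t=1$ on $P$. By Lemma \ref{graph_lem}, the first return map to the slice $t=0$ is $\phi$. The integral of $\chi$ along a return arc is negative if the arc starts in $\BB_-$, and positive if it starts in $\BB_+$.

Let $Z'$, $\chi'$ be associated with a $C^1$-close smooth embedding. They are uniformly close to $Z$, $\chi$ (Remark \ref{C1_rmk}). By Gronwall's lemma, the flow of $Z'$ is uniformly close to that of $Z$ for bounded times. Hence, on the three blocks, the first return map $\phi'$ of $Z'$ is defined, continuous, and uniformly close to $\phi$. So, $\phi'$ still satisfies Property (1) of Proposition \ref{blocks_pro}. The integrals of $\chi'$ along the return arcs also keep their signs.

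Lemma \ref{brouwer_lem} gives an orbit $(y_i)$ of $\phi'$ such that $y_i\in\BB_-$ for $i<0$, $y_0\in\BB_0$, and $y_i\in\BB_+$ for $i>0$. Let $\gamma$ be the orbit of $Z'$ with $\gamma(0)=y_0$. The integral $\int_0^t\chi'(\gamma)$ increases at each positive return after the first one. It also increases, as $t$ decreases, at each negative return. The return times are bounded, so this integral is bounded from below. Thus $\gamma$ is obstructing, and Lemma \ref{criterion_lem} applies.
\end{proof}

\begin{lem}\label{implant_lem}
Let $\Sigma\subset M$ be a properly embedded hypersurface, and let $O$ be an open set which meets $\Sigma$. Then, some isotopy compactly supported in $O$ carries $\Sigma$ to a hypersurface having a copy of $P$ inside $O$.
\end{lem}

\begin{proof}
We can assume that $(O,\Sigma\cap O)$ is diffeomorphic to $(\R^{2n+1},\R^{2n})$. Choose an isotropic circle in $O$. Its conformal symplectic normal bundle is trivial. So, it has a neighborhood contactomorphic to a neighborhood of the circle $\{y=0,s=0\}$ in $\H\times T^*\S^1$. The contactomorphisms $(y,t,s)\mapsto(\delta_\lambda y,t,\lambda^2s)$ bring any compact set into the latter neighborhood. Applying this to the graph of $-G$ over $P$, one gets an embedding $f:P\to O$ such that $f^*\alpha$ is a positive multiple of $\beta_P$.

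As a smooth embedding, $f$ is isotopic in $O$ to an embedding into $\R^{2n}$. Indeed, the core circle of $f(P)$ is unknotted, so we can assume that it lies in $\R^{2n}$. Along this circle, the unit normal vector to $f(P)$ is a loop in the unit sphere $\S^{2n-1}$ of the normal bundle, which we trivialize so that the vertical direction is constant. This sphere is simply connected. So, a rotation of the normal bundle makes $f(P)$ tangent to $\R^{2n}$ along the core; then, shrinking the factor $N_1$ and linearizing brings $f(P)$ into $\R^{2n}$.

Extend this isotopy to a compactly supported isotopy of $O$, and apply its inverse to $\Sigma$. The resulting hypersurface contains $f(P)$.
\end{proof}

\begin{proof}[Proof of Theorem $A$]
Apply Lemma \ref{implant_lem}, then Lemma \ref{robust_lem}.
\end{proof}

\begin{rmk}
The proof of Lemma \ref{robust_lem} only uses that $\beta$ and $d\beta$ are perturbed by a uniformly small amount. So, the hypersurface also stays nonconvex when the contact structure is perturbed in the $C^1$ topology.
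\end{rmk}

\section{Squeezing a modification of a flow box}\label{squeeze_sec}

We now show that the size of a modification, supported in a thin flow box, can be separated from its effect on the characteristic foliation. One first funnels the orbits of the box into a tiny ball, where a reduced copy of the modification is placed, and then one undoes the funnel. The point is that contracting a Darboux ball has a bounded cost, however far one contracts it. A similar observation, for the contact Hofer norm, is used by Hedicke-Shelukhin \cite{hs}.

In this section, the H\"older norms refer to the Euclidean coordinates $(w,z,t,s)$ of $W$. Write $\iota$ for the inclusion of $W_0$ in $W$.

\begin{pro}\label{squeeze_pro}
For every $\theta\in(0,1)$, there is a constant $C$ with the following property. Let $0<r\le1$, and let $h$ be the end of any isotopy of $W$ compactly supported in $\Int(B_r)\times(-1,1)\times\R$.

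Then, there is an embedding $j:W_0\to W$ such that
\begin{enumerate}
\item $j$ is obtained from $\iota$ by an isotopy compactly supported in
$$\Int(B_{2r})\times(-2,2)\times(-Cr^2,Cr^2);$$
\item $\|j-\iota\|_{C^{0,\theta}}\le C\,r^{2(1-\theta)}$;
\item There is an equivalence from $h(W_0)$ onto $j(W_0)$ which is the identity outside a compact subset of $\Int(B_{2r})\times(-2,2)\times\R$.
\end{enumerate}
\end{pro}

\begin{proof}
The construction depends on a parameter $\lambda\in(0,1)$, which will be chosen at the end. The letter $C$ stands for constants which depend on $n$ and $\theta$, but not on $r$, $h$ nor $\lambda$.

\medbreak
\emph{The funnel ---}
The contact flow $(\delta_{\exp(-t)})$ has the Hamiltonian $-2z$. Fix a function $E$, compactly supported in $\Int(B_2)$, equal to $-2z$ near $B_1$. For $0<\rho\le1$, put $E_\rho=\rho^2E\circ\delta_{1/\rho}$. This function is supported in $\Int(B_{2\rho})$ and equals $-2z$ near $B_\rho$. Moreover,
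$$|E_\rho|\le C\rho^2,\qquad|dE_\rho|\le C,\qquad|\partial E_\rho/\partial\rho|\le C\rho .$$
By interpolation between the first two bounds,
\begin{equation}\label{E_eqn}
\|E_\rho\|_{C^{0,\theta}}\le C\rho^{2(1-\theta)} .
\end{equation}
Fix an integer $k$ such that $2k(1-\theta)\ge1$, and a smooth function $\nu:[-2,-1]\to[0,1]$, equal to $1$ near $-2$ and to $0$ near $-1$. For $t\in[-2,-1]$, put
$$\ell(t)=\lambda^{1/k}+(1-\lambda^{1/k})\,\nu(t),\qquad\rho(t)=r\,\ell(t)^k,\qquad G_t=-\frac{\rho'(t)}{\rho(t)}\,E_{\rho(t)} .$$
Put $G_t=-G_{-t}$ for $t\in[1,2]$, and $G_t=0$ for the other values of $t$.

Let $(\psi_t)$ be the contact isotopy generated by $G$, with $\psi_{-2}=\id$. For $t\in[-2,-1]$, the map $\psi_t$ coincides on $B_r$ with $\delta_{\rho(t)/r}$, since the latter sends $B_r$ to $B_{\rho(t)}$. So, for $|t|\le1$, $\psi_t$ is a fixed map $\psi$, equal to $\delta_\lambda$ on $B_r$. One has $\psi_{-t}=\psi_t$, and in particular $\psi_t=\id$ for $|t|\ge2$.

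The derivatives $\ell'$ and $\ell''$ are bounded independently of $\lambda$. Hence $|\rho'/\rho|\le C/\ell$ and $|(\rho'/\rho)'|\le C/\ell^2$. It follows that
$$|G_t|+\Big|\frac{\partial G_t}{\partial t}\Big|\le C\,\frac{\rho^2}{\ell^2}\le Cr^2 ,$$
and, by (\ref{E_eqn}), that
$$\|G_t\|_{C^{0,\theta}(\H)}\le C\,r^{2(1-\theta)}\,\ell^{\,2k(1-\theta)-1}\le C\,r^{2(1-\theta)} .$$
Thus, \emph{uniformly with respect to $\lambda$,}
\begin{equation}\label{G_eqn}
\|G\|_{C^0}\le Cr^2,\qquad\|G\|_{C^{0,\theta}(W_0)}\le Cr^{2(1-\theta)} .
\end{equation}

\medbreak
\emph{The reduced copy ---}
The linear map
$$\Delta(w,z,t,s)=(\lambda w,\lambda^2z,\lambda t,\lambda s)$$
is a contactomorphism of $W$. Put $h_\lambda=\Delta\circ h\circ\Delta^{-1}$. The Lipschitz constant of $h_\lambda$ may be of order $1/\lambda$, and we correct this by a reparametrization of $W_0$.

Let $K=\{|w|\le1,|z|\le1,|t|\le1\}\subset W_0$. Fix a smooth function $\mu:W_0\to[0,1]$, equal to $1$ on $K$, supported in $2K$, and such that $z\,\partial\mu/\partial z\le0$. For $x=(w,z,t)\in W_0$, put
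$$\kappa(x)=\big(w,\ z-(1-\lambda)\,z\,\mu(x/\lambda),\ t\big).$$
The derivative of the middle component with respect to $z$ is at least $\lambda$. So, $\kappa$ is a diffeomorphism of $W_0$, supported in $2\lambda K$, and linearly isotopic to the identity. Its Lipschitz constant is at most $C$.

On $\lambda K$, one has $\kappa(x)=\Delta(x/\lambda)$, and therefore
$$h_\lambda(\kappa(x))=\Delta(h(x/\lambda)) .$$
Since $\|\Delta\|\le\lambda$, the derivative of this map is bounded by that of $h$. Outside $\lambda K$, one has $h_\lambda\circ\kappa=\kappa$, because $\kappa(\lambda K)=\Delta(K)$ contains the points of $W_0$ which are moved by $h_\lambda$. So, $h_\lambda\circ\kappa-\iota$ is supported in $2\lambda K$, with a Lipschitz constant independent of $\lambda$. Consequently,
\begin{equation}\label{h_eqn}
\|h_\lambda\circ\kappa-\iota\|_{C^{0,\theta}}\longrightarrow0\qquad\text{as }\lambda\to0 .
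\end{equation}

Define $j=h_\lambda\circ\kappa$ for $|t|\le1$, and $j(y,t)=(y,t,-G_t(y))$ for $|t|\ge1$. The isotopies which give $h_\lambda$ and $\kappa$ are supported in arbitrarily small neighborhoods of the origin when $\lambda$ is small. In view of (\ref{G_eqn}) and (\ref{h_eqn}), Properties (1) and (2) hold for $\lambda$ small enough.

\medbreak
\emph{The equivalence ---}
Let $t_0<1$ be such that $h$ is supported in $\{|t|\le t_0\}$. Choose a diffeomorphism $\tau$ of $[-1,1]$, equal to the identity near the ends, and such that $\tau(t)=\lambda t$ for $|t|\le t_0$. Write $\psi^*\alpha_\H=e^f\alpha_\H$. The map
$$\Theta(y,t,s)=\big(\psi(y),\ \tau(t),\ e^{f(y)}s/\tau'(t)\big)$$
is a contactomorphism of $\{|t|\le1\}$ which preserves $W_0$. It equals $\Delta$ on the support of $h$. So, it carries $h(W_0)$ onto $h_\lambda(W_0)$, within $\{|t|\le1\}$.

For $|t|\ge1$, use the equivalence of Lemma \ref{graph_lem}. Near $t=\pm1$, both maps are given on $W_0$ by $(y,t)\mapsto(\psi(y),t)$. Together, they form the equivalence required in (3).
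\end{proof}

\section{Making hypersurfaces convex}\label{convex_sec}

\begin{TB}
In a contact manifold of dimension $2n+1\ge5$, let $j:\Sigma\to M$ be a closed hypersurface. Let $\theta\in(0,1)$ and $\epsilon>0$.

Then, $j$ is isotopic to a convex hypersurface $j'$ such that $\|j'-j\|_{C^{0,\theta}}<\epsilon$.
\end{TB}

With the $C^0$ norm instead of the H\"older norm, this is the theorem of Honda-Huang. We do not reprove it. On the contrary, we rely on its main ingredient, which is the following existence theorem for plugs, in the form given by Eliashberg-Pancholi.

\begin{pro}[\cite{hh}, \cite{ep}]\label{plug_pro}
There is a compact disc $D\subset\Int(B_1)$, having the origin in its interior, with the following property. Put $Q=D\times[-\frac12,\frac12]$. For every $\sigma>0$, there is an isotopy of $W$, compactly supported in $\Int(B_1)\times(-1,1)\times\R$, which replaces the domain $Q\subset W_0$ by a hypersurface $\Pi\subset Q\times\R$, and leaves the rest of $W_0$ unchanged, so that:
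\begin{enumerate}
\item The characteristic foliation of $\Pi$ has hyperbolic zeros, admits a Lyapunov function, and is Morse-Smale. In particular, every half-orbit which stays in $\Pi$ converges to a zero.
\item If an orbit crosses $\Pi$ between $(y,-\frac12)$ and $(y',\frac12)$, then $|y-y'|<\sigma$, and $y$ lies at a distance at most $\sigma$ from $\partial D$.
\end{enumerate}
\end{pro}

We call $\Pi$ a \emph{$\sigma$-plug}. In \cite{ep}, $D$ is a standard contact disc, which we have placed in $B_1$ by a dilation. There, $\Pi$ is moreover confined close to $W_0$; we shall not need this.

\medskip
The next lemma goes back to Wilson \cite{wilson}. Assume that the zeros of $Z$ are hyperbolic. Call \emph{isolating} a compact neighborhood $U$ of the zeros such that every half-orbit contained in $U$ converges to a zero, and that the only complete orbits contained in $U$ are the zeros. There are arbitrarily small isolating neighborhoods.

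\begin{lem}\label{block_lem}
There are finitely many disjoint flow boxes $N_i\times I_i$ in $\Sigma$, and compact subsets $K_i\subset\Int(N_i)$, such that every nonconstant orbit of $Z$ crosses some $K_i\times I_i$.
\end{lem}

\begin{proof}
Let $U$ be isolating. Every nonconstant orbit leaves $U$. Cover $\Sigma\setminus\Int(U)$ by finitely many sets of the form $K\times I$, where $N\times I$ is a flow box and $K\subset\Int(N)$ is compact.

We treat these boxes one after the other, constructing a finite union $T$ of disjoint compact transverse balls. For $y\in K$, the segment $\{y\}\times I$ meets the set $T$ already built in finitely many points. So, there are a ball $N_y\subset N$ around $y$, and an open interval $I_y\subset I$, such that $N_y\times I_y$ misses $T$. Cover $K$ by compact subsets of the interiors of finitely many balls $N_y$. For these balls, choose pairwise distinct times $t_y\in I_y$, and add the balls $N_y\times\{t_y\}$ to $T$. At the end, thicken slightly every ball of $T$ along the flow.
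\end{proof}

\begin{proof}[Proof of Theorem $B$]
After a $C^\infty$-small perturbation, the zeros of $Z$ are hyperbolic. Indeed, in a Darboux chart centered at a zero, $\Sigma$ is the graph of a function. Up to a factor, the linear part of $Z$ is the sum of $\frac12\id$ and of the Hamiltonian matrix given by the Hessian of this function. It is hyperbolic for all Hessians outside a proper algebraic subset, and the jet transversality theorem applies.

Fix the boxes $N_i\times I_i$ of Lemma \ref{block_lem}, disjoint neighborhoods of them in $M$ identified with subsets of $W$, and an isolating neighborhood $U$ of the zeros which misses them.

\medbreak
\emph{Thin boxes of a definite length ---}
Fix $r_0\in(0,1)$ such that $B_{r_0}\subset\Int(D)$. For a small $r>0$, choose in each $K_i$ a maximal set of points, called \emph{centers}, whose mutual Kor\'anyi distances exceed $r_0r$. Then $K_i$ is covered by the interiors of the discs $x\cdot\delta_r(D)$, where $x$ runs over the centers.

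The volume of $B_\rho$ is proportional to $\rho^{2n}$. So, at most $(10/r_0)^{2n}$ centers lie at a distance at most $4r$ from a given one. Hence, one can color the centers with $m$ colors, \emph{where $m$ does not depend on $r$,} so that two centers of the same color are more than $4r$ apart.

After an affine change of $t$ and the inverse rescaling of $s$, we can assume that $I_i=[0,4m]$. To a center $x$ of color $c\in\{1,\dots,m\}$, associate the contactomorphism
$$\Xi_x(y,t,s)=(x\cdot y,\ t+4c-2,\ s).$$
These maps are affine, and their linear parts and the inverses of these are bounded independently of $r$. For $r$ small, the boxes $\Xi_x(B_{2r}\times[-2,2])$ lie in $N_i\times I_i$ and have disjoint interiors. Each of them contains the box
$$Q_x=\Xi_x\big(\delta_r(D)\times[-\tfrac12,\tfrac12]\big).$$
Every nonconstant orbit of $Z$ crosses the interior of some $Q_x$.

\medbreak
\emph{Insertion of the plugs ---}
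Let $\sigma>0$. Conjugate the isotopy of Proposition \ref{plug_pro} by the contactomorphism $(y,t,s)\mapsto(\delta_ry,t,r^2s)$. Apply Proposition \ref{squeeze_pro} to the result, and transport the embedding so obtained by each $\Xi_x$. For $r$ small, these modifications take place inside the chosen neighborhoods of the boxes in $M$, and their supports are disjoint. They define an embedding $j_\sigma:\Sigma\to M$ isotopic to $j$.

The H\"older norm of a sum of maps with disjoint supports is at most twice the largest of their norms. Hence,
$$\|j_\sigma-j\|_{C^{0,\theta}}\le C'r^{2(1-\theta)},$$
where $C'$ \emph{depends neither on $r$ nor on $\sigma$.} We fix $r$ so that this bound is less than $\epsilon/2$.

By Proposition \ref{squeeze_pro} (3), the hypersurface $j_\sigma$ is equivalent to the abstract manifold $\Sigma_\sigma$, endowed with a $1$-form, which is obtained from $\Sigma$ by replacing each $Q_x$ with a rescaled $\sigma$-plug $\Pi_x$. Let $V$ be the complement of $U$ and of the plugs in $\Sigma_\sigma$. It is also an open subset of $\Sigma$. Consider the vector fields $Z'$ on $\Sigma_\sigma$ which direct the characteristic foliation in $U$ and in the plugs, and which are uniformly $\sigma$-close to $Z$ on $V$.

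\medbreak
Claim 1: if $\sigma$ is small enough, every half-orbit of such a field $Z'$ converges to a zero.

Otherwise, we have a sequence $\sigma_k\to0$ and nonconvergent half-orbits $\gamma_k$ of fields $Z'_k$. Such a half-orbit cannot end inside $U$, nor inside a plug. So, it visits $V$ at arbitrarily large times, and it crosses every plug that it enters. By Proposition \ref{plug_pro} (2), it does so at a distance $O(\sigma_k)$ from the lateral boundary, with a displacement $O(\sigma_k)$.

Replace each crossing of $\Pi_x$ by the orbit of $Z$ which enters $Q_x$ at the same point, followed by a jump of size $O(\sigma_k)$. One gets a pseudo-orbit of $Z$ in $\Sigma$. The time between two jumps is bounded from below, since the boxes $Q_x$ are now fixed. Put the origin of time at a point of $V$, further and further along $\gamma_k$. A subsequence then converges, uniformly on the bounded intervals, to a complete orbit of $Z$ through a point of the closure of $V$. This orbit is not constant, so it crosses the interior of some $Q_x$. Thus, for $k$ large, $\gamma_k$ enters $\Pi_x$ at a distance from the lateral boundary which does not tend to $0$. This is a contradiction, and Claim 1 is proved.

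\medbreak
Fix such a $\sigma$. A $C^\infty$-small perturbation of $j_\sigma$, supported in the image of $V$ by the equivalence, has a characteristic foliation to which Claim 1 applies.

\medbreak
Claim 2: for a generic such perturbation $j'$, no orbit goes from a negative zero to a positive zero.

By (\ref{lie_eqn}), the linearized flow at a zero multiplies the symplectic form $d\beta$ by $e^{\chi t}$. So, the stable space of a positive zero and the unstable space of a negative zero are isotropic, and have dimension at most $n$. If the corresponding invariant manifolds met transversely along an orbit, the sum of their dimensions would be at least $2n+1$. It is thus enough to make all the connections between zeros transverse.

Those which are contained in a plug are transverse, by Proposition \ref{plug_pro} (1). Any other connection meets $V$. Since both of its ends converge to zeros, it crosses only once a small enough flow box contained in $V$. By Lemma \ref{graph_lem}, a small perturbation of the hypersurface in this box composes the holonomy with any prescribed small, compactly supported contact isotopy. The contact vector fields take all values at a given point, so one can displace the connection in every transverse direction. This is the submersion property from which the Kupka-Smale argument deduces, by Sard's theorem, that all the connections are generically transverse (compare \cite{hh}, \cite{ep}). Claim 2 is proved.

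\medbreak
Choose $j'$ as in Claim 2, so close to $j_\sigma$ that $\|j'-j\|_{C^{0,\theta}}<\epsilon$. By Claims 1 and 2, every orbit of $j'$, constant or not, converges to a negative zero as $t\to+\infty$, or to a positive zero as $t\to-\infty$. In both cases, $\int_0^t\chi$ tends to $-\infty$ at the corresponding end. So, no orbit is obstructing, and $j'$ is convex by Lemma \ref{criterion_lem}.
\end{proof}

The H\"older topologies do not separate the two behaviors.

\begin{TC}
Under the hypotheses of Theorem $B$, the hypersurface $j$ is also isotopic to a $C^1$-robustly nonconvex hypersurface $j''$ such that $\|j''-j\|_{C^{0,\theta}}<\epsilon$.
\end{TC}

\begin{proof}[Proof of Theorem $C$]
The form $\beta$ does not vanish identically, since $\xi$ has no integral hypersurface. Choose a flow box. After a translation in $\H$ and an affine change of $t$, it contains $B_{2r}\times[-2,2]$ for every small $r$. Apply Lemma \ref{implant_lem} to the hypersurface $W_0\subset W$ and to the open set $\Int(B_r)\times(-1,1)\times\R$. Then, apply Proposition \ref{squeeze_pro} to the resulting isotopy. For $r$ small, this gives a hypersurface $j''$ in $M$, isotopic to $j$, which is $\epsilon$-close to $j$ in $C^{0,\theta}$ and contains a copy of $P$. Lemma \ref{robust_lem} concludes.
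\end{proof}

\begin{rmk}
The estimate (\ref{G_eqn}) has no analogue in the Lipschitz norm, since the total contraction of the funnel tends to infinity as $\lambda\to0$. By Theorem $A$, no other construction can make the perturbation of Theorem $B$ small in this norm. However, Theorem $A$ does not exclude a perturbation which is small in $C^0$ and only \emph{bounded} in the Lipschitz norm.
\end{rmk}

\begin{qst}
Is every closed hypersurface the uniform limit of a sequence of convex hypersurfaces with uniformly bounded derivatives?
\end{qst}

\end{document}
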